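\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\O{\mathcal O}
\def\K{\mathcal K}
\def\A{\mathcal A}
\def\T{\mathcal T}
\def\fS{\mathfrak S}
\def\fB{\mathfrak B}
\def\fM{\mathfrak M}
\def\fW{\mathfrak W}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\Gm{\mathbb G_m}
\def\e{\varepsilon}
\def\la{\lambda}
\def\tilde{\widetilde}
\def\vir{\operatorname{vir}}
\def\Spec{\operatorname{Spec}}

\title{Integrality in intrinsic mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gross and Siebert construct the mirror of a normal crossings pair $(X,D)$ from an algebra whose structure constants are punctured Gromov--Witten invariants, and leave open whether these rational numbers are integers. We prove that they are whenever $K_X+D$ is nef or anti-nef. In particular, the mirrors of minimal log Calabi--Yau pairs and of minimal normal crossings degenerations of Calabi--Yau manifolds are defined over $\ZZ$. The proof identifies each structure constant with a holomorphic Euler characteristic. For non-minimal log Calabi--Yau pairs integrality fails: we exhibit a threefold for which infinitely many primes occur in the denominators.
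\end{abstract}

\maketitle

\section*{Theta functions and their products}

Let $X$ be a smooth complex variety with a simple normal crossings divisor $D=D_1+\dots+D_N$. Assume that $X$ is either projective, or projective and log smooth over a pointed affine curve. Put $\Theta=T_X(-\log D)$. An integral point $p$ of the dual cone complex of $D$ is a vector $(p_i)\in\ZZ_{\geq0}^N$ together with a connected component $Z_p$ of $\bigcap_{p_i>0}D_i$. Gross and Siebert \cite{GS1} assign to it a {\em theta function} $\vartheta_p$, and define the product
\[ \vartheta_p\,\vartheta_q=\sum_{r,A}N^A_{pqr}\,t^A\,\vartheta_r .\]
Here $N^A_{pqr}=0$ unless $c_1(\Theta)\cdot A=0$. In that case it is the degree of the virtual class of a proper Deligne--Mumford stack $M$. This stack parameterizes genus-$0$ punctured maps $(C,x_0,x_1,x_2)\to X$ of class $A$, with contact orders $-r,p,q$, and with $x_0$ constrained to a point $z$ in the interior of $Z_r$. The product is proved in \cite{GS1} to be associative in two situations:

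\medskip

(a) $K_X+D$ is nef or anti-nef;

(b) $K_X+D\equiv\sum a_iD_i$ with $a_i\geq0$, and $p,q,r$ are restricted to the {\em skeleton} $B$, given by $\sum a_ip_i=0$.

\medskip

For a log Calabi--Yau pair the spectrum of this algebra is the mirror family, and for a degeneration one takes its Proj. The points of $M$ have automorphisms, so a priori $N^A_{pqr}\in\QQ$. Whether these numbers are integers is stated as an open question in the introduction to \cite{GS1}. The answer turns out to be different in the two situations.

\medskip

{\tt Theorem 1.} {\em If $K_X+D$ is nef or anti-nef, then all $N^A_{pqr}$ are integers. More precisely, $N^A_{pqr}=\chi(M;\O^{\vir})$ whenever $c_1(\Theta)\cdot A=0$.}

\medskip

{\tt Theorem 2.} {\em There is a projective threefold $X$ with a simple normal crossings divisor $D+E$, where $K_X+D\equiv0$, $D$ has a $0$-dimensional stratum, and $E\cong\PP^2$ is disjoint from $D$, and there are integral points $p,q$ of the skeleton, with the following property. For every prime $\ell\equiv2\pmod 3$, one of the structure constants $N^A_{pq0}$ of the pair $(X,D+E)$ has $\ell$-adic valuation $-2$.}

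\medskip

{\tt Remarks.} (1) When $X\setminus D$ is affine, log Calabi--Yau, and contains a dense torus, integrality follows from the enumerative construction of Keel and Yu \cite{KY} and the comparison theorem of Johnston \cite{Jo}. The non-archimedean mirror algebra of Keel, White and Yu \cite{KWY} is defined over $\ZZ$ when the interior has no complete rational curves. Integrality is also available when the walls arise by scattering from explicit initial data, as for Looijenga pairs \cite{GHK} and blow-ups of toric varieties \cite{AG}. Theorem 1 imposes no condition on $X\setminus D$ or on the strata of $D$. It includes degenerations of compact Calabi--Yau manifolds of any dimension with $K_X+D\equiv0$. Toroidal pairs are also allowed in situation (a) of \cite{GS1}, but we consider only simple normal crossings.

(2) We analyze $\O^{\vir}$ separately at each root of unity, where it is governed by quotients of symmetric curves. This is the method of Givental and Tonita \cite{GT}. For $D=\emptyset$ it was applied to the integrality of Gopakumar--Vafa invariants by Chou and Lee \cite{CL,Ch}. In the punctured theory the obstruction theory is relative to a singular, non-reduced stack, which can have automorphisms at its generic points. We realize this stack as the central fiber of a family. One part of the symmetric locus is then removed by specialization, and the rest by a dimension count.

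\section*{Punctured maps as a central fiber}

Fix $p,q,r,A,z$ with $c_1(\Theta)\cdot A=0$. We assume that $D_i\cdot A=p_i+q_i-r_i$, since otherwise $M$ is empty. Hypothesis (a) will be used only through the following consequence:
\begin{equation}\label{zero}
\text{\em $c_1(\Theta)$ has degree $0$ on each component of each curve in $M$.}
\end{equation}

We begin with stacks which carry no log structure. Choose an ample bundle $L$ on $X$ such that $|D_i\cdot\gamma|\leq L\cdot\gamma$ for all complete curves $\gamma$. Choose bases in the fibers of $L$ and $\O(D_i)$ at $z$, using the canonical section when $z\notin D_i$.

For $n=2,3$, let $\fS_n$ be the stack of prestable genus-$0$ curves with marked points $x_0,\dots,x_{n-1}$ and line bundles $L_0,\dots,L_N$ trivialized at $x_0$. We require that $|\deg L_i|\leq\deg L_0$ on each component for all $i\geq 0$, and that components with $\deg L_0=0$ have at least three special points. This stack is \'etale over the stack of prestable curves, so a stratum with $k$ nodes has dimension $n-3-k$.

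For fixed total degrees, $\fS_n$ is a quotient $[H/G]$, where $H$ is smooth and quasi-projective, and $G$ is a product of general linear groups. Indeed, $\omega_C(\sum x_j)\otimes L_0^4$ and its products with $L_1,\dots,L_N$ are very ample. The space $H$ of bases in their spaces of sections is a torus bundle over a locally closed subscheme of a Hilbert scheme of pointed curves.

Let $\fB_n$ parameterize, in addition, sections $s_i$ of $L_i$, $1\leq i\leq N$, with $s_i(x_0)=0$ if $z\in D_i$, and $s_i(x_0)=1$ otherwise. It is affine over $\fS_n$. The pairs $(L_i,s_i)$ define a map from $C$ to $\A:=[\CC/\Gm]^N$.

Finally, let $\K_n$ be the Deligne--Mumford stack of ordinary genus-$0$ stable maps $f$ to $X$ with $n$ marked points and $f(x_0)=z$. Pulling back $L$ and the $\O(D_i)$, we obtain a representable morphism
\[ \e:\K_n\to\fB_n.\]
The map $X\to\A$ is smooth, with relative tangent bundle $\Theta$. So $\e$ has a perfect obstruction theory with virtual tangent complex $R\pi_*f^*\Theta(-x_0)$, of rank $c_1(\Theta)\cdot f_*[C]$. We write $\e^!$ for the virtual pull-back in rational Chow groups \cite{Man} and in K-theory of coherent sheaves \cite{Qu}.

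Let $\fS\subset\fS_3$ be the part where the total degrees are those of $A$. The dual graph of a curve in $\fS$ is a tree, rooted at the vertex $v_0$ carrying $x_0$. We write $e<v$ if the edge $e$ lies on the path from $v_0$ to $v$. A {\em flag} is a special point of a component, so that each node gives two flags. There is a unique way to assign {\em slopes} $u_y\in\ZZ^N$ to the flags $y$ so that the slopes at $x_0,x_1,x_2$ are $-r,p,q$, the two slopes at each node are opposite, and
\begin{equation}\label{bal}
\sum_{y\in C_v}u_{y,i}=\deg L_i|_{C_v}.
\end{equation}
Let $u_e$ be the slope at the branch of the node $e$ closer to $x_0$.

Let $\T$ be the bundle of tangent lines at $x_0$, and $\tilde\fS$ its total space over $\fS$. Near a point of the zero section, $\tilde\fS$ is smooth over the affine space whose coordinates are the fiber coordinate $w_0$ and the smoothing parameters $w_e$ of the nodes. Denote by $\delta,\la_e$ the corresponding basis of the lattice of exponents, and put
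\[ h_{v,i}:=r_i\delta+\sum_{e<v}u_{e,i}\la_e.\]
Let $P$ be the saturation of the monoid generated by $\delta$, all $\la_e$, and all $h_{v,i}$. The pull-backs of the toric varieties $\Spec\CC[P]$ glue to an affine birational morphism $\tilde\fM\to\tilde\fS$. Indeed, on fine saturated log schemes $W$ over $\tilde\fS$, they represent the condition that all $h_{v,i}$ lie in the ghost sheaf $\overline{\mathcal M}_W$. Define
\[ \fM:=\{w_0=0\}\subset\tilde\fM.\]
It is a Cartier divisor of pure dimension $0$, with normal bundle $\T$.

\medskip

{\tt Proposition 1.} {\em There is a morphism $\fM\to\fB_3$ over $\fS_3$ such that $M$ is open and closed in $\K_3\times_{\fB_3}\fM$, and $[M]^{\vir}=\e^![\fM]$.}

\medskip

{\tt Proof.} We unwind the definition in \cite[\S3]{GS1}. There $[M]^{\vir}$ is the virtual pull-back of the fundamental class of the stack of point-constrained punctured maps to the Artin fan of $X$. The obstruction theory is the one above \cite[\S4.2]{ACGS}. Replacing the Artin fan by $\A$, adding the datum $L_0$, and imposing the open conditions defining $\fS$ change this stack only by \'etale morphisms, and do not affect the virtual class.

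A punctured map to $\A$ over a log scheme $W$ is a collection of $N$ piecewise linear functions $h_i$ on the dual graphs (cf.\ \cite{MW}). They have the prescribed slopes on the legs, and their values at the vertices lie in $\overline{\mathcal M}_W$. The puncture imposes one more condition: the canonical section of $\O(h_i(v_0))$ vanishes if $r_i>0$. The underlying map is given by the bundles $L_i=\O(h_i)$ with their canonical sections, and on a component of a geometric fiber we have
\begin{equation}\label{restr}
L_i|_{C_v}=\O(h_i(v))\otimes\O_{C_v}\Big(\sum_y u_{y,i}\,y\Big).
\end{equation}

The point constraint is a fiber product with the origin $B\Gm^\dagger\subset[\CC/\Gm]$ over the evaluation space of the puncture. It adds a section $\delta$ of $\overline{\mathcal M}_W$ for which the canonical section of $\O(\delta)$ vanishes, and an isomorphism $\O(\delta)\cong\T$. It requires that $h_i(v_0)=r_i\delta$. It also lifts the image of $x_0$ from $\A$ to $z\in X$, by matching the resulting trivializations of $L_i|_{x_0}=\O(h_i(v_0))\otimes\T^{-r_i}$ with fixed bases at $z$, which we take to be the ones chosen above. The condition at the puncture is now automatic.

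By (\ref{restr}) the slopes satisfy (\ref{bal}), and hence $h_i(v)=h_{v,i}$. So our data amount to a log map from $W$ to the zero section of $\tilde\fS$ for which all $h_{v,i}$ lie in $\overline{\mathcal M}_W$. This functor is represented by $\fM$. Since $X\to\A$ is strict, lifts of a punctured map to $X$ are the same as lifts of the underlying map. It remains to fix $A$, $Z_p$ and $Z_q$, which is an open and closed condition. $\square$

\medskip

Accordingly, we define $\O^{\vir}:=\e^!\O_{\fM}$.

Call a point of $\tilde\fM$ {\em tailed} if some node separates $x_0$ from both $x_1$ and $x_2$. Call it {\em horizontal} if it lies in the closure of the locus of singular curves in $\tilde\fM\setminus\fM$. Both loci are closed.

\section*{Quotient curves}

The quotient of a log curve by a symmetry need not have opposite slopes at a node, because the two branches may be rotated with different orders. We therefore use a weaker notion. It is a variant of the description of log curves by leading coefficients in \cite{FT}.

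Let $b=(C,L_i,s_i)$ be a closed point of $\fB_n$. A {\em slope system} on $b$ consists of vectors $u_y\in\QQ^N$ satisfying (\ref{bal}), such that the two slopes at each node $e$ are $u_e$ (on the branch closer to $x_0$) and $-\kappa_eu_e$, with $\kappa_e\in\QQ_{>0}$. Let $J$ be the set of pairs $(v,i)$ with $s_i|_{C_v}\not\equiv0$. By a {\em solution} we mean a rational solution $(\delta,\la_e)$ of the system
\begin{equation}\label{sys}
-u_{x_0,i}\,\delta+\sum_{e<v}u_{e,i}\,\la_e=0,\qquad (v,i)\in J.
\end{equation}

A {\em frame} is a choice of a non-zero tangent vector at each flag. It allows one to speak of the leading coefficient of a rational section at a flag. Given a frame and a sufficiently divisible integer $m$, there are unique rational sections $\sigma_{v,i}$ of $L_i^m|_{C_v}$ which have divisors $m\sum_yu_{y,i}\,y$, leading coefficient $1$ at $x_0$, and equal leading coefficients on the two branches of each node. The slope system is {\em matched} if, for some frame and some $m$,
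\begin{equation}\label{match}
s_i^m|_{C_v}=\sigma_{v,i}\quad\text{for all }(v,i)\in J.
\end{equation}

\medskip

{\tt Lemma 1.} {\em The slope system of a point of $\fM$ is matched, and has a non-negative solution with $\delta>0$. If the point is horizontal, there is also a non-zero non-negative solution with $\delta=0$.}

\medskip

{\tt Proof.} Split the log structure at the point. This gives bases of $\O(\delta)=\T$ and of the lines $\O(\la_e)$, which are the products of the two tangent lines at the nodes. Choose a frame inducing these bases. The splitting also gives bases of $\O(h_{v,i})$, and hence, by (\ref{restr}), rational sections of $L_i|_{C_v}$. Since the splitting is multiplicative, these are the sections $\sigma_{v,i}$ with $m=1$. We have $(v,i)\in J$ exactly when the monomial $w^{h_{v,i}}$ is a unit at our point, and then $\sigma_{v,i}$ is the canonical section $s_i$.

For any prime divisor through the point in a chart of $\tilde\fM$, the orders of vanishing of $w_0$ and the $w_e$ form a non-negative solution. Take first a component of $\fM$, and then a component of the horizontal locus. $\square$

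\medskip

{\tt Lemma 2.} {\em The points of $\fB_n$ which admit a matched slope system with $k$ linearly independent solutions are covered by countably many constructible sets of dimension at most $n-2-k$.}

\medskip

{\tt Proof.} There are countably many choices of a stratum of $\fS_n$, the slopes, $J$ and $m$. Fix them, and let $\nu$ be the number of nodes. The stratum has dimension $n-3-\nu$. Over a point of it, (\ref{match}) determines the sections $s_i$ from the frame up to finitely many choices. Rescaling the frame multiplies the $\sigma_{v,i}$, $(v,i)\in J$, by characters of a torus. In the matrix of these characters, the column of each flag is a multiple of a column of the system (\ref{sys}). So this matrix has rank at most $\nu+1-k$, and the total dimension is at most $(n-3-\nu)+(\nu+1-k)$. $\square$

\medskip

Let $g$ be an automorphism of $b$ of finite order such that all $L_i$ descend to $C/g$. A component of $C/g$ with $\deg L_0=0$ may have fewer than three special points. Let us see when this happens. The stabilizer of a component of $C$ fixes the flag leading to $x_0$. If the component lies on the path from $x_0$ to another marked point, a second flag is fixed as well, and so three or more special points form at least three orbits. Otherwise they form at least two. Thus an unstable component of $C/g$ has exactly two nodes and no marked points. All $L_i$ are trivial on it. Contracting all such components, we obtain a point $b/g\in\fB_n$. This construction works in families.

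\medskip

{\tt Lemma 3.} {\em A $g$-invariant matched slope system on $b$ induces a matched slope system on $b/g$. A non-zero non-negative solution for $b$ induces one for $b/g$, with $\delta$ multiplied by a positive number.}

\medskip

{\tt Proof.} Frames modulo roots of unity form an affine space over $\QQ$, modeled on a power of $\CC^\times\otimes\QQ$. Those satisfying (\ref{match}) for some $m$ form a non-empty $g$-stable affine subspace. By averaging, we can choose such a frame which is $g$-invariant modulo roots of unity. Likewise we average the solution.

Let $m_y$ be the ramification index of $C\to C/g$ at the flag $y$. Give the image of $y$ the slope $u_y/m_y$, and the $m_y$-th tensor power of the tangent vector. This is a slope system with a frame. For sufficiently divisible $m$ its sections $\sigma_{v,i}$ pull back to those on $C$, since they have the same divisors and satisfy the same conditions on leading coefficients. So (\ref{match}) holds on $C/g$. We get a solution by multiplying $\delta$ by $m_{x_0}$, and $\la_e$ by the ramification index of the branch closer to $x_0$.

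Now contract an unstable component between consecutive edges $e$ and $e'$, where $e$ is closer to the root. By (\ref{bal}), $u_{e'}=\kappa_eu_e$. The remaining slopes therefore form a slope system, and $\la_e+\kappa_e\la_{e'}$ serves as the value of the solution on the new edge. On the contracted component, the ratio of the two leading coefficients of $\sigma_{v,i}$ is $\theta^{m u_{e',i}}$, where $\theta\in\CC^\times$ does not depend on $i$. This factor is absorbed by rescaling the tangent vector on the remaining branch of $e$ by a rational power of $\theta$. $\square$

\medskip

Let $\K_n^0\subset\K_n$ be the part where $c_1(\Theta)\cdot f_*[C]=0$.

\medskip

{\tt Lemma 4.} {\em Let $V$ be an irreducible variety mapping to $\fB_n$. If the closure $\fW$ of its image has negative dimension, then $\e^![V]=0$ on $V\times_{\fB_n}\K_n^0$.}

\medskip

{\tt Proof.} Choose resolutions of singularities $\fW'\to\fW$ and $V'\to V$ such that the map lifts to $\phi:V'\to\fW'$. As a representable morphism of smooth stacks, $\phi$ has a Gysin pull-back. It commutes with $\e^!$ \cite{Man}, so $\e^![V']=\phi^!\e^![\fW']$. But $\e^![\fW']$ is a class of negative dimension on a Deligne--Mumford stack, and hence is zero. Now push forward along $V'\to V$. $\square$

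\medskip

Consider a family $V\to\fM$ with an automorphism $g$ of finite order. Let $M_V^g$ be the fixed scheme of $g$ in $V\times_{\fM}M$. It parameterizes the lifts $f$ which factor through $C/g$. The invariant part of $R\pi_*f^*\Theta(-x_0)$ is the analogous complex for $C/g$, and defines a virtual pull-back $\e_g^!$ along $M_V^g\to V$.

\medskip

{\tt Proposition 2.} {\em If an irreducible variety $V$ maps to the horizontal or to the tailed locus of $\fM$, then $\e_g^![V]=0$.}

\medskip

{\tt Proof.} The bundles $L_i$ descend to $C/g$ over an open subset of $V$ which contains the image of $M_V^g$. We replace $V$ by this subset.

In the horizontal case, consider the map $V\to\fB_3$ given by $b\mapsto b/g$. By Lemmas 1 and 3, each point of the image has a matched slope system with two independent solutions. By Lemma 2, and because $\CC$ is uncountable, the closure of the image has dimension at most $-1$. Invariant lifts are constant on the contracted components. So $M_V^g$ is open in $V\times_{\fB_3}\K_3$, with the same obstruction theory. By (\ref{zero}) it maps to $\K_3^0$, and Lemma 4 applies.

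In the tailed case, after replacing $V$ by a finite cover, a separating node becomes a section. The separating nodes are linearly ordered, so $g$ fixes each of them. Cut the curves there into $C'\ni x_0$ and $C''$. The restriction $b'$ of $b$ to $C'$ lies in $\fB_2$. It inherits a matched slope system, and a solution with $\delta>0$. By Lemmas 3 and 2, the image of the map $V\to\fB_2$ given by $b\mapsto b'/g$ again has dimension at most $-1$. By (\ref{zero}), restriction of lifts gives a factorization
\[ M_V^g\to V\times_{\fB_2}\K_2^0\to V.\]
The invariant part of the cohomology of $f^*\Theta|_{C''}(-\text{node})$ defines an obstruction theory for the first arrow. The three obstruction theories are compatible, by the exact sequence of restriction from $C$ to $C'$. By functoriality \cite{Man}, $\e_g^![V]$ is a virtual pull-back of a class which vanishes by Lemma 4. $\square$

\section*{Localization at roots of unity}

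Let $K^G(Y)$ denote the complexified Grothendieck group of $G$-equivariant coherent sheaves on a quasi-projective scheme $Y$. Here $G$ is a product of general linear groups, with maximal torus $T$. Subscripts will denote localization over the representation ring. We use three known facts.

\medskip

(i) The restriction $K^G(Y)\to K^T(Y)$ is injective (the splitting principle). For $\zeta\in T$, the push-forward $K^T(Y^\zeta)_\zeta\to K^T(Y)_\zeta$ is an isomorphism \cite{Th}.

(ii) If the action is proper, then $K^G(Y)$ is the direct sum of its localizations at finitely many conjugacy classes of finite order. The Riemann--Roch map $\tau$ identifies $K^G(Y)_1$ with the complexified Chow group of $[Y/G]$ \cite[\S\S3, 5]{EG}. If moreover $[Y/G]$ is proper, then $\chi=\deg\tau$ on this summand. (The summand is spanned by push-forwards from a finite cover by a scheme, where this is the usual Riemann--Roch theorem.)

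(iii) The map $\tau$ intertwines the two virtual pull-backs, up to the Todd class of the virtual tangent complex. This follows from its compatibility with smooth pull-back, specialization to the normal cone, and restriction to the zero section of a vector bundle \cite[Chapter 18]{Fu}.

\medskip

{\tt Proof of Theorem 1.} Write $\fS=[H/G]$, and let $\tilde U\supset U$ and $Y$ be the pull-backs of $\tilde\fM\supset\fM$ and $M$ to $H$. The first two are affine over $H$, and $Y$ is locally closed in a scheme of maps of bounded degree over $U$. So all three are quasi-projective, and $G$ acts properly on $Y$. We claim that
\begin{equation}\label{claim}
\O^{\vir}=0\quad\text{in }K^T(Y)_\zeta\quad\text{for every $\zeta\neq1$ of finite order.}
\end{equation}
By (i) and (ii), this implies that $\O^{\vir}\in K^G(Y)_1$, and hence that $\chi(M;\O^{\vir})=\deg\tau(\O^{\vir})$. By (iii), $\tau(\O^{\vir})$ is the sum of $\e^![\fM]$ and of classes of negative dimension, which vanish. So $N^A_{pqr}$ equals the integer $\chi(M;\O^{\vir})$.

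To prove (\ref{claim}), remove the horizontal and the tailed loci from $\tilde U$ and $U$, and denote the resulting divisor by $\iota:U^\circ\to\tilde U^\circ$. The curves over $\tilde U^\circ\setminus U^\circ$ are smooth, have three marked points, and so have no automorphisms. Thus all fixed points of $\zeta$ in $\tilde U^\circ$ lie in $U^\circ$. By (i), $\O_{\tilde U^\circ}=\iota_*\beta$ for some $\beta\in K^T(U^\circ)_\zeta$. Therefore
\[ \O_{U^\circ}=\iota^*\iota_*\beta=(1-\T^{-1})\,\beta .\]
For a curve without a tail, the stabilization map to $(\PP^1;0,1,\infty)$ is an isomorphism near $x_0$. So $\T$ is equivariantly trivial on $U^\circ$, and $\O_{U^\circ}=0$ in $K^T(U^\circ)_\zeta$.

Let $R$ be the fixed locus of $\zeta$ in $U\setminus U^\circ$. By the excision sequence and (i), the localized class of $\O_U$ is a push-forward from $R$. Put $Y'=Y\times_UR$. It now suffices to show that $\e^!\alpha=0$ in $K^T(Y')_\zeta$ for every $\alpha\in K^T(R)$.

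Over $[R/T]$, the element $\zeta$ defines an automorphism $g$ of the universal family. Let $j:(Y')^\zeta\to Y'$ be the inclusion. Take a two-term equivariant resolution of $R\pi_*f^*\Theta(-x_0)$, and let $N_0\to N_1$ be its moving part on $(Y')^\zeta$. We follow the proof of virtual localization in \cite{CKL,Qu}. The bundle $N_0^*$ surjects onto the conormal sheaf of $j$, and so defines a virtual pull-back $j^!$. The excess intersection formula and functoriality \cite[\S2]{Qu} give
\[ j^!j_*=\Lambda_{-1}(N_0^*),\qquad j^!\e^!\alpha=\Lambda_{-1}(N_1^*)\,\e_g^!\alpha.\]
After localization at $\zeta$, both $j_*$ and $\Lambda_{-1}(N_0^*)$ are invertible, and hence so is $j^!$. Thus it suffices to show that $\e_g^!\alpha$ vanishes at $\zeta$.

Decomposing sheaves on $R$ into eigensheaves of $\zeta$, and twisting by characters of $T$, we may assume that $\alpha$ is equivariant for the torus $\bar T=T/\langle\zeta\rangle$. The same is then true of $\e_g^!\alpha$. Its localization at $\zeta\in T$ is the image of its localization at $1\in\bar T$. By (ii) and (iii), the latter vanishes if $\e_g^!$ is zero on the $\bar T$-equivariant Chow groups of $R$. Rationally these agree with the $T$-equivariant ones. By definition, those are spanned by classes of irreducible varieties $V$ in finite-dimensional approximations to $[R/T]$. Each such $V$ maps to the horizontal or to the tailed locus. Proposition 2 completes the proof. $\square$

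\section*{Application to the canonical wall structure}

In this section $K_X+D\equiv0$, and $(X,D)$ satisfies the assumptions of \cite[\S1.1]{GS2}: $D$ has a $0$-dimensional stratum, and its strata obey certain connectedness conditions. We work modulo an arbitrary ideal $I$ with finite complement in the monoid of curve classes.

The skeleton $B$ has an integral affine structure outside codimension two. It carries the {\em canonical wall structure} of \cite{GS2}, which has finitely many walls modulo $I$. The function of a wall is the exponential of a monomial $t^Az^m$, with $m$ tangent to the wall, times a rational punctured invariant. For a general point $x$ of a wall, let $f_x$ be the product of the functions of all walls through $x$.

For a general point $y\in B$, the expansion $\vartheta_p(y)$ is the sum of the final monomials of broken lines which come from infinity carrying $z^p$ and end at $y$. A line carrying $z^m$ moves in the direction $-m$. When it crosses a wall or a cone of codimension one at $x$, with primitive conormal vector $n$, its monomial is multiplied by a term of $(t^\kappa f_x)^{|n(m)|}$. Here $\kappa$ is the class of the corresponding one-dimensional stratum if $x$ lies in a cone of codimension one, and $\kappa=0$ otherwise. By \cite[Theorems B, C]{GS2} and \cite{GHS}, expansion at $y$ is a ring homomorphism, and $\sum_AN^A_{pqr}t^A$ is the coefficient of $z^r$ in $\vartheta_p(y)\vartheta_q(y)$ for $y$ near $r$.

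\medskip

{\tt Corollary 1.} {\em The functions $f_x$ have integer coefficients.}

\medskip

{\tt Proof.} We may take $x$ integral. In a small convex conical neighborhood $\Omega$ of $x$, all walls and cones of codimension one lie in one hyperplane $n=0$. Choose an integral vector $\xi$ with $n(\xi)=1$, and put $p=kx+\xi$, $q=kx-\xi$, where $k\gg0$.

Consider a broken line for $p$ or $q$ which survives modulo $I$ and ends in $\Omega$. The number of its bends and the change of $m$ at each bend are bounded independently of $k$. So are the number of its crossings of cones of codimension one, and the normal component of $m$ at each such crossing. Following the line from infinity, we find inductively that $m=kx+O(1)$, and that it crosses only those cones which contain $x$. Following it backwards from the endpoint, we then see that it stays in $\Omega$.

Hence for $y\in\Omega$ with $n(y)>0$ we have $\vartheta_p(y)=z^p$ and $\vartheta_q(y)=t^\kappa f_xz^q$. All exponents in the product $t^\kappa f_xz^{2kx}$ lie in $\Omega$. So its coefficients are structure constants, which are integers by Theorem 1. Since $I$ is arbitrary, the factor $t^\kappa$ can be canceled. $\square$

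\medskip

{\tt Corollary 2.} {\em For every prime $\ell$, we have $\vartheta_p^{\,\ell}\equiv\vartheta_{\ell p}\pmod\ell$.}

\medskip

{\tt Proof.} Let $\Psi^\ell(t^Az^m)=t^{\ell A}z^{\ell m}$. By Corollary 1, $(t^\kappa f_x)^{\ell k}\equiv\Psi^\ell((t^\kappa f_x)^k)$ modulo $\ell$. So the broken lines for $\ell p$ which survive modulo $\ell$ are obtained from those for $p$ by applying $\Psi^\ell$. Thus $\vartheta_{\ell p}(y)\equiv\Psi^\ell(\vartheta_p(y))\equiv\vartheta_p(y)^\ell$.

It remains to see that a non-zero combination of the $t^A\vartheta_r$ modulo $\ell$ has a non-zero expansion. Take a term with minimal $L\cdot A$, and $y$ in a maximal cone containing $r$. Modulo non-zero curve classes, each $\vartheta_{r'}(y)$ is $z^{r'}$ or $0$, and $\vartheta_r(y)$ is $z^r$. So the monomial $t^Az^r$ does not cancel. $\square$

\medskip

{\tt Remark.} For cluster varieties this congruence was conjectured by Fock and Goncharov \cite{FG}. The argument deducing it from the integrality of walls is known in that setting; see \cite{Ma}.

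\section*{A non-minimal pair}

Let $\Pi\to\PP^2$ be the $\PP^1$-bundle obtained from the total space of $\O(3)$ by adding a section $E$ at infinity. The normal bundle of $E$ is $\O(-3)$. Let $D_1$ be the zero section, and $D_2$ the graph of a cubic form which vanishes on a line and a transverse conic. Let $X'$ be the blow-up of $\Pi$ at a point of the conic in $D_1\cap D_2$ not lying on the line. We keep the same names for the proper transforms. Then $-K_{X'}=D_1+D_2$.

Next blow up the line, to obtain $X\to X'$, and let $D$ be the reduced preimage of $D_1+D_2$. Then $K_X+D=0$. Near a node of the cubic, the divisor $w(w-xy)=0$ becomes $xw'(w'-y)=0$, where $w=xw'$. So $D$ has simple normal crossings and $0$-dimensional strata. It is disjoint from $E$. The pair $(X,D+E)$ is in situation (b). We take for $p,q$ the contact orders $1$ with $D_1$ and with $D_2$.

The threefold $X'$ is toric. Let $a$ be the class of a line in $E$, $f$ that of a general fiber, and $c$ that of the proper transform of the fiber through the blown-up point. The latter is a $(-1,-1)$-curve. The toric divisors are three divisors $H_i$ lying over lines, $E$, $D_1$, and the exceptional divisor $E'$. The intersection numbers are
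\[ \begin{array}{c|rrrrrr}
 &H_1&H_2&H_3&E&D_1&E'\\ \hline
a&1&1&1&-3&0&0\\
c&-1&-1&0&1&0&1\\
f&0&0&0&1&1&0
\end{array}\]
The Mori cone is generated by $a$, $c$ and $f-c$, and $-K_{X'}\equiv2D_1$ is nef.

For $A=da+kc$ or $A=f+da+kc$ with $E\cdot A\geq0$, let $R_A$ be the genus-$0$ relative invariant of $(X',E)$ with $E\cdot A$ unordered simple contact points. In the second case we impose one point condition.

\medskip

{\tt Lemma 5.} {\em If $A=f+da+kc$ and $E\cdot A=0$, then $R_A$ is the structure constant $N^A_{pq0}$ of $(X,D+E)$, where $A$ is pulled back to $X$.}

\medskip

{\tt Proof.} Consider a curve of class $A$ through a general point $z$. By the table, its components of $D_1$-degree $0$ lie in $E$ or in the curve $H_1\cap H_2$ of class $c$, and so miss $D_1+D_2$. The remaining component passes through $z$, and meets all toric divisors non-negatively. This forces its class to be $f$, so it is the fiber through $z$. It misses $D_1\cap D_2$, and meets each of $D_1,D_2$ transversally at one point. Therefore passing to $X$, adding $D$ to the boundary, and marking these two points changes neither the moduli space of log maps nor its virtual class. For $r=0$ the point constraint is the usual one. Finally, logarithmic and relative invariants of $(X',E)$ agree \cite{AMW}. $\square$

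\medskip

{\tt Proof of Theorem 2.} Consider the absolute genus-$0$ invariants of $X'$:
\[ \Phi=\sum\langle\ \rangle_{da+kc}\,Q^dS^k,\qquad W=\sum\langle pt\rangle_{f+da+kc}\,Q^dS^k.\]
For series in $Q$ and $S$, a subscript $k$ will denote the coefficient of $S^k$.

We compute $W$ by the toric mirror theorem \cite{Gi}. The mirror map comes from the classes $da+kc$ which are negative on exactly one toric divisor. It multiplies the Novikov monomial of a class $A$ by $e^{-(E\cdot A)\gamma}$, where
\[ \gamma(u,v)=\sum_k\gamma_k(u)v^k=\sum_{d>0}\sum_{k=0}^d\frac{(-1)^{d+k}(3d-k-1)!}{(d-k)!^2\,d!\,k!}\,u^dv^k.\]
Among the classes of anticanonical degree $2$, only $f$ contributes to the $H^0$-component of the I-function. Hence $\log W=\gamma(Q/W^3,SW)$. From now on put $u=Q/W_0^3$. In orders $S^0$ and $S^1$ we get
\begin{equation}\label{mirror}
W_0=e^{\gamma_0(u)},\qquad W_1\,(1+3u\gamma_0'(u))=W_0^2\,\gamma_1(u).
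\end{equation}

Now degenerate $X'$ to the normal cone of $E$. The second component is $\Pi$, relative to its zero section. Let $c_{d,j}$ be its genus-$0$ invariant of class $da+jf$ with $j$ ordered simple contacts at fixed general points. Introduce
\begin{align*}
F(x)&=\sum R_{da+kc}\,Q^dS^kx^{k-3d}=\sum_{k\geq1}S^kx^k\varphi_k(Q/x^3),\\
F^\bullet(x)&=\sum R_{f+da+kc}\,Q^dS^kx^{k+1-3d}=\sum_{k\geq0}S^kx^{k+1}\omega_k(Q/x^3),\\
\psi(y)&=\sum c_{d,k+1}\,Q^d\,y^k/k!=\sum_{k\geq0}\psi_k(Q)\,y^k.
\end{align*}
A connected genus-$0$ plane curve of degree $d>0$ passes through at most $3d-1$ general points. So for $k\geq1$,
\begin{equation}\label{supp}
\deg\omega_k\leq(k+1)/3<\operatorname{ord}_Q\psi_k.
\end{equation}

In the degeneration formula \cite{Li} for $\Phi$ or $W$, a vertex on the side of $X'$ with contact orders $\mu_i$ has virtual dimension $\sum(1-\mu_i)$, after the point condition is imposed. So only simple contacts contribute, and the vertices on the side of $\Pi$ receive point insertions. The formula is a sum over trees. Root them at a vertex on the side of $X'$: at the marked one for $W$, and at any one, weighted by its degree in $S$, for $\Phi$. We obtain
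\begin{equation}\label{tree}
S\partial_S\Phi=(S\partial_SF)(x),\quad y=F'(x),\quad x=\psi(y),\quad W=F^\bullet(x).
\end{equation}
Here $x,y\in\QQ[[Q,S]]$ are defined by the two middle equations. Geometrically it is clear that $\varphi_1=\omega_0=1$ and $\omega_1=0$. Therefore
\[ y_0=0,\quad y_1=1,\quad x_0=W_0,\quad x_1=\psi_1=W_1.\]

Let $\ell=3d-1$ be a prime. We compute modulo $Q^{d+1}$, and put $\Lambda=\ZZ_{(\ell)}[Q]/(Q^{d+1})$. Since $d<\ell$, the formula for $\gamma$ shows that all $W_k\in\Lambda$, and that $u$ is another generator of $\Lambda$. We also use the integrality of genus-$0$ Gopakumar--Vafa invariants \cite{IP,Ch}: $\langle\ \rangle_A=\sum_{m|A}n_{A/m}/m^3$ with integers $n_A$. It gives $\Phi_k\in\Lambda$ for $0<k<\ell$. Since $\langle\ \rangle_{\ell c}=\ell^{-3}$, it also gives $\Phi_\ell\in\ell^{-3}+\Lambda$.

We claim that $\varphi_k(u),y_k,\omega_k(u),\psi_k,x_k$ lie in $\Lambda$ for $k<\ell$. This holds for $k\leq1$. Let $2\leq k\leq\ell$, and assume it for smaller indices. Modulo $\Lambda$, the coefficients of $S^k$ in (\ref{tree}) read
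\begin{align*}
k\Phi_k&\equiv kW_0^k\varphi_k(u), & y_k&\equiv W_0^{k-1}\big(k\varphi_k(u)-3u\varphi_k'(u)\big),\\
x_k&\equiv W_1y_k+\psi_k, & 0&\equiv W_0^{k+1}\omega_k(u)+x_k.
\end{align*}
For $k<\ell$ the first line gives $\varphi_k(u),y_k\in\Lambda$. The second then gives $\omega_k(u)+W_0^{-k-1}\psi_k\in\Lambda$. By (\ref{supp}), these two summands involve different powers of $u$. So each of them lies in $\Lambda$, and the claim follows.

Now take $k=\ell$. By (\ref{supp}), $\psi_\ell=0$ modulo $Q^{d+1}$. Using (\ref{mirror}), we find successively, modulo $\ell^{-1}\Lambda$,
\begin{align*}
\varphi_\ell(u)&\equiv\ell^{-3}e^{-\ell\gamma_0(u)}, & y_\ell&\equiv\ell^{-2}W_0^{-1}\big(1+3u\gamma_0'(u)\big),\\
x_\ell&\equiv\ell^{-2}W_0\,\gamma_1(u), & \omega_\ell(u)&\equiv-\ell^{-2}W_0^{-\ell}\gamma_1(u).
\end{align*}
Since $d<\ell$, we have $W_0^\ell\equiv1$ modulo $\ell\Lambda$. Taking the coefficient of $u^d$, we conclude that
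\[ R_{f+da+\ell c}\equiv\frac{(-1)^d\,(\ell-1)!}{\ell^2\,(d-1)!^2\,d!}\pmod{\ell^{-1}\ZZ_{(\ell)}}.\]
The right side has valuation $-2$. Since $E\cdot(f+da+\ell c)=0$, the left side is a structure constant by Lemma 5. $\square$

\medskip

{\tt Example.} For $\ell=2$ we have, modulo $Q^2$, $W_0=1-2Q$, $W_1=Q$, $W_2=0$ and $\varphi_2=1/8$. Then (\ref{tree}) gives $y_2=W_0/4$, $x_2=Q/4$, and $\omega_2=-u/4$. Thus $N^{f+a+2c}_{pq0}=-1/4$. The denominator comes from the double cover of the curve $c$, on which $c_1(\Theta)$ is negative, in violation of (\ref{zero}).

\medskip

{\tt Remark.} Contracting $E$ produces a log Calabi--Yau minimal model with one quotient singularity, of type $\frac13(1,1,1)$. So integrality fails already for log resolutions of dlt minimal models, when the exceptional divisors are included in the boundary. The same threefold with boundary $D$ alone has an integral mirror algebra, by Theorem 1.

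\end{document}
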